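\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\M{\mathcal{M}}
\def\epsilon{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Sharp interface limits of the Allen--Cahn equation with space-dependent noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Allen--Cahn equation on a torus of dimension $N\ge2$, driven by a noise which is smooth in space and white, or asymptotically white, in time. We prove that its sharp interface limit is stochastic mean curvature flow, for all times and through singularities. Earlier derivations of this flow required a noise that is constant in space. For additive noise and a symmetric potential, the correlation time only has to be much larger than $\epsilon^2|\log\epsilon|$, where $\epsilon$ is the interface width, and this order is optimal. For transport noise we treat white noise itself, and identify the limit left open by R\"oger and Weber. We also construct the limiting level set flow, by showing that solutions of geometric equations depend continuously on the characteristic flow of their first order part. Under a nondegeneracy condition on the noise, an initially smooth interface almost surely does not fatten.
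\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

The subject of this paper is the limit $\epsilon\to0$ in the randomly forced Allen--Cahn equation
\begin{equation}\label{ac}
u_t=\Delta u+\epsilon^{-2}f(u)+\epsilon^{-1}\xi^\delta(t,x),\quad 0<t\le t_*,\ x\in\T^N,\qquad u(0,\cdot)=u_0^\epsilon,
\end{equation}
and in its analogue with transport noise. Here $\T^N=\R^N/\mathbb Z^N$, $N\ge2$, and $t_*>0$ is arbitrary. Our standing assumptions are the following.

\begin{itemize}
\item[(A1)] $f\in C^\infty(\R)$ has exactly three zeros $-1<a<1$, with $f'(\pm1)<0$ and $\int_{-1}^1f=0$.

\item[(A2)] $\xi^\delta(t,x)=\sum_{i\ge1}\sigma_i(x)\dot B_i^\delta(t)$, where $\sum_i\|\sigma_i\|_{C^k}<\infty$ for every $k$. The $B_i$ are independent two-sided Brownian motions, $B_i^\delta=\rho_\delta*B_i$, and $\rho_\delta=\delta^{-1}\rho(\cdot/\delta)$ for a probability density $\rho\in C_c^\infty(0,1)$.

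\item[(A3)] The data $u_0^\epsilon\in C(\T^N)$ are deterministic and uniformly bounded. There is $v_0\in C(\T^N)$ such that, for each $\alpha>0$, the functions $\pm(u_0^\epsilon-a)$ have a positive lower bound on $\{\pm v_0\ge\alpha\}$, uniformly for small $\epsilon$.
\end{itemize}

Thus $\xi^\delta$ is a Gaussian field with correlation time $\delta$, and it becomes white in time as $\delta=\delta(\epsilon)\to0$. Let $\phi$ be the standing wave, so that $\phi''+f(\phi)=0$, $\phi(\pm\infty)=\pm1$ and $\phi(0)=a$. Both $u_0^\epsilon=a+v_0$ and $u_0^\epsilon=\phi(v_0/\epsilon)$ satisfy (A3). For a small constant $\beta$, let $\bar c(\beta)$ be the speed of the increasing bistable wave $\bar cU'=U''+f(U)+\beta$. Then $\bar c(0)=0$ and $c_0:=\bar c'(0)=2/\int\phi'^2$.

Equation \eqref{ac} describes two phases of equal energy under a fluctuating external field. The formal argument of Kawasaki and Ohta \cite{ko} predicts that the boundary of the phase $\{u\approx1\}$ moves with outer normal velocity $V$ given by
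\begin{equation}\label{law}
V\,dt=-\kappa\,dt+c_0\sum_i\sigma_i(x)\circ dB_i ,
\end{equation}
where $\kappa$ is the sum of the principal curvatures and $\circ$ denotes Stratonovich integration.

Without noise, this was proved for all times by Evans, Soner and Souganidis \cite{ess}; see also \cite{bss}. With noise, it has been proved when the $\sigma_i$ are constants. Funaki \cite{fu} treated convex plane curves, Weber \cite{we} smooth hypersurfaces for short times, Alfaro, Antonopoulou, Karali and Matano \cite{aakm} the generation and profile of the layer, and Lions and Souganidis \cite{ls1,ls2} the level set flow for all times. In these works the noise is mild, which for a mollified Brownian motion means roughly $\delta\gg\epsilon^{2/3}$. We refer to \cite{fu2} for a survey, and to \cite{efhp,ghm} for recent work on random fronts in other scaling regimes.

Much less is known when the noise depends on $x$. R\"oger and Weber \cite{rw} proved tightness for a model with transport noise, but did not identify the limit. Funaki, Nakada and Yokoyama \cite{fny} constructed local solutions of the limiting law for convex curves. To our knowledge, no sharp interface limit with a space-dependent limiting noise has been proved, even for short times. There are two obstacles. The flow \eqref{law} has not been defined past singularities. Moreover, $\nabla\xi^\delta$ has size $\delta^{-1/2}$, so the classical comparison estimates multiply every error by $\exp(C\delta^{-1/2})$.

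Our starting point is the method by which Ding \cite{ding} computed average speeds for $u_t=u_{xx}+f(t/T,u)$. There, a traveling wave is perturbed by a corrector, which is an exponentially damped integral of the past forcing, or is replaced by a family of frozen waves. It is then shifted vertically and horizontally as in \cite{fm}. A residual of size $\nu$ in the equation costs only $O(\nu)$ in the speed, uniformly in time. In the variables $t/\epsilon^2$ and $x/\epsilon$, the profile of \eqref{ac} across the interface solves an equation of this type with $T=\delta/\epsilon^2$. We reduce the residual to $o(\epsilon)$, and move the resulting error in the speed into the law of the interface. A new stability estimate for that law shows that the error is not amplified.

\subsection{The limiting flow}

Write $\hat p=p/|p|$, $\M(p,M)=\tr M-M\hat p\cdot\hat p$ and $\Sigma=\T^N\times\mathbb S^{N-1}$. All Hamiltonians below are positively homogeneous of degree one in $p$, and their norms are taken on $\Sigma$.

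\begin{defi}\label{df-adm}
A Hamiltonian $H(t,x,p)$ is admissible if it belongs to $C([0,t_*];C^{20}(\Sigma))$. Its characteristic flow is the family of diffeomorphisms $\varphi_t=(X_t,\hat P_t)$ of $\Sigma$ given by
$$\dot X=-\nabla_pH(t,X,P),\qquad \dot P=\nabla_xH(t,X,P),\qquad\varphi_0=\mathrm{id}.$$
We denote by $X_{s,t}$ the first component of $\varphi_t\circ\varphi_s^{-1}$, lifted to $\R^N$.
\end{defi}

For an admissible $H$, the level set equation
\begin{equation}\label{ls}
v_t=\M(\nabla v,D^2v)+H(t,x,\nabla v),\qquad v(0,\cdot)=v_0,
\end{equation}
has a unique viscosity solution. Now let $H_i(x,p)$, $i\ge0$, satisfy $\sum_i\|H_i\|_{C^k}<\infty$ for every $k$. We wish to solve
\begin{equation}\label{sls}
dv=\big(\M(\nabla v,D^2v)+H_0(x,\nabla v)\big)dt+\sum_{i\ge1}H_i(x,\nabla v)\circ dB_i,\qquad v(0,\cdot)=v_0 .
\end{equation}
The law \eqref{law} corresponds to $H_0=0$ and $H_i=c_0\sigma_i(x)|p|$. The Stratonovich characteristic equations of \eqref{sls} generate a stochastic flow $\varphi$ of smooth diffeomorphisms of $\Sigma$, see \cite{ku}.

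\begin{theo}\label{th-flow}
For every $v_0\in C(\T^N)$ there is a random function $v\in C([0,t_*]\times\T^N)$ with the following properties.
\begin{itemize}
\item[\rm(i)] The solutions of \eqref{ls} with $H=H_0+\sum_{i\ge1}H_i\dot B_i^\delta$ converge to $v$ as $\delta\to0$, uniformly and in probability.
\item[\rm(ii)] The same is true for every sequence of random admissible Hamiltonians whose characteristic flows converge in probability to $\varphi$ in $C([0,t_*];C^3)$.
\item[\rm(iii)] The map $v_0\mapsto v$ preserves order and commutes with continuous nondecreasing changes of the dependent variable. If $v_0$ is Lipschitz, then $v$ is almost surely Lipschitz in $x$, uniformly in $t$.
\end{itemize}
\end{theo}

We call $v$ the solution of \eqref{sls}. Solutions were obtained in the same way, by continuous extension from smooth noises, for Hamiltonians independent of $x$ \cite{ls1}, for Hamiltonians linear in $p$ \cite{cfo}, and for one noise multiplying a Riemannian quadratic Hamiltonian \cite{fgls}. See \cite{so} for an account of the theory, including first order equations. Theorem \ref{th-flow} allows a second order term together with infinitely many noises whose Hamiltonians depend on $x$, need not be convex and need not commute.

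As in \cite{ls1,so}, we double the variables and use a test function which solves the doubled first order equation. As in \cite{fgls}, this function is a kind of distance. The usual difficulty is that it stays smooth only for a time which shrinks with the penalization. We observe that, for homogeneous Hamiltonians, it is needed only on one annulus $|x-y|\asymp r$, and that there it stays smooth for a time independent of $r$.

\subsection{Sharp interface limit for additive noise}

We say that $u^\epsilon$ \emph{converges to the phases of} $v$ if, for every $\alpha>0$,
\begin{equation}\label{phases}
\sup\big\{|u^\epsilon(t,x)-\sgn v(t,x)|:\ \alpha\le t\le t_*,\ |v(t,x)|\ge\alpha\big\}\to0\quad\hbox{in probability}.
\end{equation}

\begin{theo}\label{th-add}
Let {\rm(A1)--(A3)} hold and let $\delta=\delta(\epsilon)\to0$. Assume one of the following:
\begin{itemize}
\item[\rm(a)] $f$ is odd and $\delta/(\epsilon^2|\log\epsilon|)\to\infty$; in this case set $d=0$;
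\item[\rm(b)] $\epsilon/\delta\to\ell\in[0,\infty)$; in this case set $d(x)=\frac\ell2\,\bar c''(0)\|\rho\|_{L^2}^2\sum_i\sigma_i(x)^2$.
\end{itemize}
Then the solution of \eqref{ac} converges to the phases of the solution of \eqref{sls} with $H_0=d(x)|p|$ and $H_i=c_0\sigma_i(x)|p|$.
\end{theo}

So \eqref{law} holds in case (a), and for every balanced $f$ when $\delta\gg\epsilon$. Both ranges go beyond mild noise, also for constant $\sigma_i$. The drift $d$ is the limit of $\epsilon^{-1}\E\,\bar c(\epsilon\xi^\delta)$. It reflects the principle, proved in \cite{ding} for almost periodic forcing, that a slowly forced wave moves at the mean of the frozen speeds. The next statement shows that the scale in (a) cannot be lowered.

\begin{pro}\label{pro-sharp}
Let $f(u)=u-u^3$ and $\sum_i\sigma_i(x_0)^2>0$. There is $c_1>0$ such that the following holds if $\epsilon^2\le\delta\le c_1\epsilon^2|\log\epsilon|$. For each open interval $I\subset(0,t_*)$, with probability tending to one, $u^\epsilon(\cdot,x_0)$ takes both values $1$ and $-1$ in $I$.
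\end{pro}

\subsection{Sharp interface limit for transport noise}

R\"oger and Weber \cite{rw} introduced the equation
\begin{equation}\label{rw}
du=\big(\Delta u+\epsilon^{-2}f(u)\big)dt+\sum_iY_i(x)\cdot\nabla u\circ dB_i,\qquad u(0,\cdot)=u_0^\epsilon,
\end{equation}
as a phase field model for the stochastic curvature flow studied by Yip \cite{yip}. We assume that $\sum_i\|Y_i\|_{C^k}<\infty$ for every $k$. The equation is solved by composing $u$ with the stochastic flow of $-\sum_iY_i\circ dB_i$, which removes the noise term and leaves a parabolic equation with random coefficients.

\begin{theo}\label{th-transport}
Let {\rm(A1)} and {\rm(A3)} hold. The solution of \eqref{rw} converges to the phases of the solution of \eqref{sls} with $H_0=0$ and $H_i=Y_i(x)\cdot p$.
\end{theo}

Here the noise stretches the layer on time scales shorter than its relaxation time, so a frozen profile is not accurate enough. We use a damped corrector, as \cite{ding} does for rapid oscillations, and integrate it along the trajectories of the noise.

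\subsection{Effects of the noise on fattening}

Statement \eqref{phases} says nothing on the set $\{v=0\}$. Without noise this set can acquire an interior, even from a smooth initial surface \cite{iw}. A nondegenerate noise prevents this.

\begin{theo}\label{th-fat}
Let $v_0$ be smooth, with $\nabla v_0\ne0$ on $\{v_0=0\}$. Suppose that some finite linear combination of the $H_i$, $i\ge1$, is positive on $\Sigma$. Then, for each $t\in(0,t_*]$, the set $\{v(t,\cdot)=0\}$ almost surely has Lebesgue measure zero.
\end{theo}

Under the assumptions of Theorem \ref{th-add}, $u^\epsilon$ is uniformly bounded with probability tending to one (see Section 4). We therefore obtain convergence on the whole torus.

\begin{cor}
In Theorem {\rm\ref{th-add}}, let $v_0$ be as in Theorem {\rm\ref{th-fat}}, and suppose that some finite linear combination of the $\sigma_i$ is positive. Then $u^\epsilon(t,\cdot)\to\sgn v(t,\cdot)$ in $L^1(\T^N)$, in probability, for every $t\in(0,t_*]$.
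\end{cor}

That a spatially constant noise can remove fattening was shown for particular singular data in \cite{dln,sy}. Our proof combines the Cameron--Martin theorem with the familiar fact that only countably many members of a disjoint family can have positive measure.

\begin{rem}
{\rm We do not treat noise that is rough in space, nor $\delta=C\epsilon^2|\log\epsilon|$ with a fixed large $C$. Uniqueness for \eqref{sls} is meant in the sense of Theorem \ref{th-flow} (ii). We do not prove a comparison principle for an intrinsically defined class of pathwise solutions.}
\end{rem}

\section{Preliminary}

This section collects the facts on level set equations, stochastic flows and one-dimensional waves that we need. Functions on $\T^N$ are regarded as periodic functions on $\R^N$.

\subsection{Level set equations and approximate distances}

At $p=0$ we set $H=0$, and we replace $\M(p,M)$ by $\tr M-\lambda_{\min}(M)$ for sub-solutions and by $\tr M-\lambda_{\max}(M)$ for super-solutions.

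\begin{lem}[\cite{bss,giga,ggis}]\label{lem-known}
Let $H$ be admissible. Then \eqref{ls} satisfies the comparison principle and has a unique continuous solution $v$. A continuous nondecreasing function of a sub-solution (super-solution) is again a sub-solution (super-solution). For every $\alpha\in\R$, the indicator function of $\{v>\alpha\}$ is a super-solution.
\end{lem}

Let $0<r\le1$. A function $S(x,y)$, defined for $r/8\le|x-y|\le3r$, is called a \emph{$\theta$-distance at scale $r$} if
$$S(x,y)=r\Lambda\Big(y,\frac{x-y}r\Big),\qquad \big\|\Lambda(y,w)-|w|\big\|_{C^2(\T^N\times\{1/8\le|w|\le3\})}\le\theta .$$
We always write $p=\nabla_xS$ and $p'=-\nabla_yS$, and $D^2S[\zeta]$ stands for $D^2S\,\zeta\cdot\zeta$.

\begin{lem}\label{lem-dist}
There is $\theta_0=\theta_0(N)\in(0,1/100)$ with the following property. If $S$ is a $\theta_0$-distance at scale $r$, then at each point $|p|,|p'|\in[1/2,2]$, and there is a rotation $J$ with $J\hat p'=\hat p$ such that
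$$\big|D^2S[(Je,e)]\big|\le\frac r{8N}\quad\hbox{for all unit vectors }e .$$
\end{lem}

\begin{proof}
We have $p=\nabla_w\Lambda$ and $p'=p-r\nabla_y\Lambda$. Hence we can take $|J-I|\le C\theta_0r$. Moreover $D^2S[(Je,e)]=rD^2\Lambda[(e,(Je-e)/r)]$, and this is at most $C(\theta_0+\theta_0^2)r$ in absolute value.
\end{proof}

\subsection{Convergence of characteristic flows}

\begin{lem}\label{lem-wz}
There is an integer $k=k(N)\ge20$ for which the following holds. Let $\delta=\delta(\epsilon)\to0$, and let
$$H^\epsilon=H_0+\sum_{i\ge1}H_i\dot B_i^\delta+R^\epsilon+\tilde R^\epsilon$$
be admissible. Assume that $\sup_t\|\tilde R^\epsilon(t)\|_{C^k}\to0$ in probability. Assume that $R^\epsilon(t)$ is centered, is determined by the increments of the $B_i$ on $[t-2\delta,t]$, and satisfies
$$\delta^{1/2}\sup_t\big(\E\|R^\epsilon(t)\|_{C^k}^m\big)^{1/m}\to0\quad\hbox{for every }m .$$
Then the characteristic flows of $H^\epsilon$ converge in probability to $\varphi$ in $C^{2/5}([0,t_*];C^8)$.
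\end{lem}

\begin{proof}
Choose $L^2$-Sobolev spaces on $\Sigma$ and an integer $k$ such that $C^k\subset\mathcal H'\subset\mathcal H\subset C^{20}$ and the middle embedding is Hilbert--Schmidt. The Hilbert tensor norm over $\mathcal H'$ then dominates the projective tensor norm over $\mathcal H$.

The characteristic equations, with their variational equations up to order $8$, form a system driven linearly by the path $\int_0^tH^\epsilon\in\mathcal H$. We use Lyons' continuity theorem \cite[Theorem 8.5]{fh}: for $C_b^3$ vector fields, the solution is locally Lipschitz in the initial point and in the $2/5$-H\"older rough path. For a Brownian path with its Stratonovich lift, that solution is the Stratonovich solution. The vector fields may be cut off, because $\varphi$ and its derivatives are almost surely bounded. So it suffices to show that $\int_0^tH^\epsilon$, with its iterated integrals, converges in probability to the Stratonovich lift of $tH_0+\sum_iH_iB_i$.

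Translation of a rough path by a Lipschitz path is continuous, so we may discard $H_0$ and $\tilde R^\epsilon$. If $R^\epsilon=0$, the claim follows by summation from the convergence of the mollifier approximations of each pair $(B_i,B_j)$, see \cite[Chapter 15]{fv}.

To include $R^\epsilon$, let each of $A,A'$ be either $R^\epsilon$ or $\sum_iH_i\dot B_i^\delta$. Suppose that their norms in $L^m(\mathbb P;\mathcal H')$, $m\ge4$, are at most $a_1\delta^{-1/2}$ and $a_2\delta^{-1/2}$. We claim that
\begin{equation}\label{blocks}
\Big\|\int_s^tA\Big\|_{L^m}\le Ca_1|t-s|^{1/2},\qquad
\Big\|\iint_{s<t''<t'<t}A(t'')\otimes A'(t')\,dt''dt'\Big\|_{L^{m/2}}\le Ca_1a_2|t-s| .
\end{equation}
Both bounds are immediate if $t-s\le\delta$. Otherwise cut $[s,t]$ into consecutive intervals $I_j$ of length $\delta$, the last possibly shorter. The integrals $\int_{I_j}A$ are centered, and they are independent within each residue class of $j$ modulo $3$. This gives the first bound. In the double integral, the cells $I_i\times I_j$ with $i\ge j-2$ contribute at most $Ca_1a_2|t-s|$ by H\"older's inequality. The remaining terms $(\sum_{i\le j-3}\int_{I_i}A)\otimes\int_{I_j}A'$ are martingale differences within each residue class. Burkholder's inequality in Hilbert space completes the proof of \eqref{blocks}.

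The constant $a_1$ or $a_2$ attached to $R^\epsilon$ tends to zero, and the one attached to $\sum_iH_i\dot B_i^\delta$ is bounded. By Kolmogorov's criterion for rough path distances \cite[Theorem 3.3]{fh}, adding $R^\epsilon$ changes the lift by $o(1)$ in probability.
\end{proof}

\subsection{Waves with a time-dependent forcing}

Let $L=\partial_z^2+f'(\phi)$ and $Qg=g-\phi'\int g\phi'/\int\phi'^2$. Denote by $BUC^j$ the functions on $\R$ with bounded, uniformly continuous derivatives up to order $j$. By the linear stability of $\phi$ \cite[Section 5.4]{he} and parabolic smoothing, for small $\gamma>0$,
\begin{equation}\label{gap}
\|e^{\tau L}Qg\|_{BUC^2}\le C(1+\tau^{-1/2})e^{-2\gamma\tau}\|g\|_{BUC^1},\qquad\tau>0 .
\end{equation}
Waves in general time-dependent media were studied by Shen \cite{shen}. We need smooth dependence on a small forcing, so we construct them directly.

\begin{lem}\label{lem-wave}
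There are $\beta_0,\gamma,q_0,M_0>0$ and a $C^{4k}$ map $b\mapsto(\psi[b],c[b])$, with bounded derivatives, from $\{b\in C_b(\R):\|b\|_\infty<\beta_0\}$ into $C_b(\R;BUC^2)\times C_b(\R)$. It vanishes at $b=0$ and commutes with time shifts. The function $U=\phi+\psi[b]$ solves
\begin{equation}\label{wave}
U_\tau+c(\tau)U_z=U_{zz}+f(U)+b(\tau),\qquad(\tau,z)\in\R^2,
\end{equation}
and the following statements hold.
\begin{itemize}
\item[\rm(i)] $U_z\ge0$ and $U_z+|U_{zz}|\le Ce^{-\gamma|z|}$.
\item[\rm(ii)] $f(U)-f(U+q)\ge\gamma q-M_0qU_z$ for $0\le q\le2q_0$.
\item[\rm(iii)] $|c[b](\tau)-c[\tilde b](\tau)|\le C\sup_{\tau'\le\tau}e^{-\gamma(\tau-\tau')}|b(\tau')-\tilde b(\tau')|$.
\item[\rm(iv)] $c[\beta]=\bar c(\beta)$ for constants $\beta$. If $f$ is odd, then $c[-b]=-c[b]$.
\end{itemize}
\end{lem}

\begin{proof}
Put $n(\psi)=f(\phi+\psi)-f(\phi)-f'(\phi)\psi$. We solve
\begin{equation}\label{fixed}
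\psi(\tau)=\int_{-\infty}^\tau e^{(\tau-\tau')L}Q\big[b+n(\psi)-c\psi_z\big](\tau')\,d\tau',\qquad
c=\frac{\int(b+n(\psi))\phi'\,dz}{\int(\phi'+\psi_z)\phi'\,dz}.
\end{equation}
This choice of $c$ makes $b+n(\psi)-c(\phi'+\psi_z)$ orthogonal to $\phi'$, so \eqref{fixed} implies \eqref{wave}. By \eqref{gap}, the right side of the first equation is a smooth function of $(b,\psi)$ near $(0,0)$. It vanishes at $(0,0)$, together with its derivative in $\psi$. The implicit function theorem gives the required map.

Uniqueness gives the shift invariance, hence the first part of (iv). For odd $f$, the pair $(-U(\tau,-z),-c)$ solves the problem for $-b$, which gives the second part. For (iii), subtract two copies of \eqref{fixed} and use the weighted norm $\|g\|_\tau=\sup_{\tau'\le\tau}e^{-\gamma(\tau-\tau')}\|g(\tau')\|$. This yields
$$\|\psi-\tilde\psi\|_\tau\le C\|b-\tilde b\|_\tau+C\beta_0\|\psi-\tilde\psi\|_\tau ,$$
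and (iii) follows for small $\beta_0$.

Choose $q_0,z_0,\gamma_1>0$, and decrease $\beta_0$, so that $f'\le-\gamma_1$ on $[U,U+2q_0]$ when $|z|\ge z_0$, and $U_z\ge\phi'/2$ when $|z|\le z_0$. The function $U_z$ is a bounded entire solution of $w_\tau+cw_z=w_{zz}+f'(U)w$. The maximum principle on $\{|z|\ge z_0\}$ gives $0\le U_z\le Ce^{-\gamma|z|}$ for small $\gamma$. Interior estimates give the same upper bound for $|U_{zz}|$. Finally, (ii) holds for $|z|\ge z_0$ if $\gamma\le\gamma_1$, and for $|z|\le z_0$ if $M_0$ is large.
\end{proof}

\section{Construction of the limiting flow}

We prove Theorem \ref{th-flow} in Section 3.1 and Theorem \ref{th-fat} in Section 3.2.

\subsection{Proof of Theorem \ref{th-flow}}

Let $v^1,v^2$ solve the level set equations of two admissible Hamiltonians $H^1,H^2$, and set
$$m(t,r)=\max_{|x-y|\le r}\big(v^1(t,x)-v^2(t,y)\big).$$
The next estimate involves the Hamiltonians only through their flows.

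\begin{lem}\label{lem-key}
There is $\theta_1=\theta_1(N)>0$ with the following property. Let $0<r\le1$ and $0<s'-s\le1$. Suppose that
$$\|X^1_{s,t}-x\|_{C^3(\Sigma)}\le\theta_1\quad\hbox{and}\quad\|X^1_{s,t}-X^2_{s,t}\|_{C^2(\Sigma)}\le\theta_1r\quad\hbox{for }t\in[s,s'].$$
Then $m(t,r/2)\le m(s,2r)$ for $t\in[s,s']$.
\end{lem}

\begin{proof}
We first solve
\begin{equation}\label{doubled}
S_t=H^1(t,x,\nabla_xS)-H^2(t,y,-\nabla_yS),\qquad S(s,x,y)=|x-y|,
\end{equation}
by characteristics. The pairs $(x,\nabla_xS)$ and $(y,-\nabla_yS)$ follow the characteristic equations of $H^1$ and $H^2$, respectively. By homogeneity, $S$ is constant along characteristics. In the variables $y$ and $w=(x-y)/r$, the characteristics are given by
$$\Xi_t(y,w)=\Big(X^2_{s,t}(y,\hat w),\ \frac{X^1_{s,t}(y+rw,\hat w)-X^2_{s,t}(y,\hat w)}r\Big),\qquad\frac1{16}\le|w|\le4 .$$
The second component equals
$$\int_0^1D_xX^1_{s,t}(y+\lambda rw,\hat w)\,w\,d\lambda+r^{-1}\big(X^1_{s,t}-X^2_{s,t}\big)(y,\hat w).$$
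Hence $\|\Xi_t-\mathrm{id}\|_{C^2}\le C(N)\theta_1$, for every value of $r$. If $\theta_1$ is small, $\Xi_t$ is a diffeomorphism onto a neighborhood of $\{1/8\le|w|\le3\}$, and its inverse is $C(N)\theta_1$-close to the identity in $C^2$. Thus $\Lambda=|w|\circ\Xi_t^{-1}$ defines a classical solution $S$ of \eqref{doubled} on $[s,s']$, and $S(t,\cdot,\cdot)$ is a $\theta_0$-distance at scale $r$.

For $|x-y|\le2r$ define
$$\Pi(t,x,y)=K\Big(\frac{S(t,x,y)}r+\frac{t-s}4-1\Big)_+^4,$$
with $\Pi=0$ for $|x-y|\le r/8$. Then $\Pi=0$ for $|x-y|\le r/2$, and $\Pi\ge K/16$ for $|x-y|=2r$. Fix $K>32(\|v^1\|_\infty+\|v^2\|_\infty)$. Suppose that the conclusion fails. Then, for small $\iota>0$, the function
$$v^1(t,x)-v^2(t,y)-\Pi(t,x,y)-\frac\iota{s'-t}$$
attains its maximum at a point with $s<t<s'$ and $|x-y|<2r$. We apply the parabolic Crandall--Ishii lemma \cite[Theorem 8.3]{cil} there. For each $\iota'>0$ it gives a limiting superjet $(a_1,\nabla_x\Pi,M_1)$ of $v^1$ and a limiting subjet $(a_2,-\nabla_y\Pi,M_2)$ of $v^2$ such that
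\begin{equation}\label{ci}
a_1-a_2>\Pi_t,\qquad\begin{pmatrix}M_1&0\\0&-M_2\end{pmatrix}\le D^2\Pi+\iota'(D^2\Pi)^2 .
\end{equation}

If $\Pi=0$ at this point, then $\Pi_t$, $\nabla\Pi$ and $D^2\Pi$ vanish. Thus $M_1\le0\le M_2$, and the equations give $a_1\le0\le a_2$. This contradicts \eqref{ci}.

If $\Pi>0$, then $\nabla_x\Pi=\vartheta p$, $-\nabla_y\Pi=\vartheta p'$ and $\Pi_t=\vartheta(S_t+r/4)$ for some $\vartheta>0$. Subtract the two viscosity inequalities. By homogeneity and \eqref{doubled}, the Hamiltonians cancel $\vartheta S_t$ exactly, and we obtain
$$\vartheta r/4\le\M(p,M_1)-\M(p',M_2).$$
Take $J$ from Lemma \ref{lem-dist} and an orthonormal basis $e_1,\dots,e_{N-1}$ of $(p')^\perp$. The vectors $Je_j$ form an orthonormal basis of $p^\perp$. Each $(Je_j,e_j)$ is orthogonal to $\nabla S$, so $D^2\Pi[(Je_j,e_j)]=\vartheta D^2S[(Je_j,e_j)]$. By \eqref{ci},
$$\M(p,M_1)-\M(p',M_2)=\sum_j\big(M_1Je_j\cdot Je_j-M_2e_j\cdot e_j\big)\le\vartheta r/8+O(\iota').$$
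Letting $\iota'\to0$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{th-flow}$]
Consider first deterministic admissible Hamiltonians $H^n$ whose flows converge in $C([0,t_*];C^3)$ to a family $\varphi_t$ of diffeomorphisms. Composition and inversion of $C^3$ diffeomorphisms are continuous, so $X^n_{s,t}$ converges in $C^3$, uniformly in $s,t$. Hence there is a partition $0=t_0<\dots<t_{n_0}=t_*$, of mesh at most one, such that $\|X^n_{t_j,t}-x\|_{C^3}\le\theta_1$ for $t\in[t_j,t_{j+1}]$ and all large $n$.

Fix $r\le1$. For large $n,n'$, Lemma \ref{lem-key} applies to the corresponding solutions $v^n,v^{n'}$ on $[t_j,t_{j+1}]$, at scale $4^{-j}r$. Chaining these estimates gives
$$\sup_{[0,t_*]\times\T^N}\big(v^n-v^{n'}\big)\le\max_{|x-y|\le2r}\big(v_0(x)-v_0(y)\big).$$
So $(v^n)$ is a Cauchy sequence. Interlacing two sequences shows that its limit depends only on $v_0$ and $\varphi$.

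For the stochastic flow, Lemma \ref{lem-wz} with $R^\epsilon=\tilde R^\epsilon=0$ provides such a sequence almost surely. This defines $v$. Statements (i) and (ii) follow by passing to almost surely convergent subsequences. The first part of (iii) is inherited from Lemma \ref{lem-known}. For $n=n'$, Lemma \ref{lem-key} applies at every scale and bounds the Lipschitz constant of $v^n(t,\cdot)$ by $4^{n_0}$ times that of $v_0$.
\end{proof}

\subsection{Proof of Theorem \ref{th-fat}}

Let $h=\sum_i\lambda_iH_i$ be a finite combination which is positive on $\Sigma$. For $\mu\in\R$, let $v^\mu$ solve \eqref{sls} with $H_0$ replaced by $H_0+\mu h$.

\begin{lem}\label{lem-sep}
If $\mu<\mu'$, then almost surely $\{v^\mu(t,\cdot)\ge0\}\cap\{v^{\mu'}(t,\cdot)\le0\}=\emptyset$ for all $t\in(0,t_*]$.
\end{lem}

\begin{proof}
Let $H^n=H_0+\sum_iH_i\dot B_i^{\delta_n}$, and let $v^{\mu,n}$ solve \eqref{ls} for $H^n+\mu h$. Choose $\delta_n\to0$ so that, almost surely, the flows of $H^n$ converge, $v^{\mu,n}\to v^\mu$ and $v^{\mu',n}\to v^{\mu'}$. Fix such a realization, and fix $\alpha>0$ with $\nabla v_0\ne0$ on $\{|v_0|\le3\alpha\}$.

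For $\bar\mu\in[\mu,\mu']$ put $\zeta=\M(\nabla v_0,D^2v_0)+\bar\mu h(x,\nabla v_0)$. Let $\Psi^n(t,x;\lambda)$ be the solution by characteristics of $\Psi_t=H^n(t,x,\nabla\Psi)$ with datum $v_0+\lambda\zeta$. As $(t,\lambda)\to0$, the map $x\mapsto X^n_t(x,\nabla(v_0+\lambda\zeta))$ tends to the identity in $C^3$, uniformly in $n$. So for small $t,\lambda$ the function $\Psi^n$ is a classical solution on $\{|v_0|\le2\alpha\}$, and it tends to $v_0$ in $C^2$. Its derivatives in $\lambda$ and $\bar\mu$ solve the linearized equation, so they are constant along characteristics. Therefore $\Psi=\Psi^n_{\bar\mu}(t,x):=\Psi^n(t,x;t)$ satisfies
\begin{equation}\label{short}
\Psi_t=\M(\nabla\Psi,D^2\Psi)+(H^n+\bar\mu h)(t,x,\nabla\Psi)+o(1),\qquad\partial_{\bar\mu}\Psi\ge t/C,
\end{equation}
as $t\to0$, uniformly in $n$ and $\bar\mu$.

Fix $\mu<\mu_1<\mu_2<\mu'$, and let $\pi$ be the truncation at the levels $\pm\alpha$. Extend $\pi(\Psi^n_{\bar\mu})$ by $\pi(v_0)$ outside $\{|v_0|\le2\alpha\}$. By \eqref{short} and Lemma \ref{lem-known},
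$$\pi(v^{\mu,n})\le\pi(\Psi^n_{\mu_1})\quad\hbox{and}\quad\pi(\Psi^n_{\mu_2})\le\pi(v^{\mu',n})$$
on a time interval $[0,s]$ independent of $n$. Since $\Psi^n_{\mu_2}-\Psi^n_{\mu_1}\ge(\mu_2-\mu_1)t/C$, letting $n\to\infty$ proves the lemma for $0<t\le s$.

By compactness there is $\iota>0$ such that $\{v^{\mu,n}(s,\cdot)\ge-2\iota\}\subset\{v^{\mu',n}(s,\cdot)\ge2\iota\}$ for large $n$. Let $\pi_1$ be continuous and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[\iota,\infty)$. Then $\pi_1(v^{\mu,n}+2\iota)\le\pi_1(v^{\mu',n}-\iota)$ at time $s$, and hence at all later times by Lemma \ref{lem-known}. Letting $n\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{th-fat}$]
Let $Z_\mu$ be the measure of $\{v^\mu(t,\cdot)=0\}$. By Lemma \ref{lem-sep}, $\sum_\mu\E Z_\mu\le1$ over every finite set of parameters. Hence $\E Z_\mu=0$ for some $\mu$. Replacing $H_0$ by $H_0+\mu h$ amounts to replacing $B_i(t)$ by $B_i(t)+\mu\lambda_it$. By the Cameron--Martin theorem, this gives an equivalent law on $[-1,t_*]$. In view of Theorem \ref{th-flow} (i), the laws of $v^\mu$ and $v$ are equivalent. Thus $Z_0=0$ almost surely.
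\end{proof}

\section{Convergence for additive noise}

Section 4.1 gives a deterministic criterion, which is used again in Section 5. Section 4.2 identifies the limit of the wave speeds, and Section 4.3 completes the proofs.

\subsection{Super-solutions and a convergence criterion}

Along a sequence $\epsilon\to0$, and with $\tau=t/\epsilon^2$, consider
\begin{equation}\label{gen}
u_t=\Delta u+Y(t,x)\cdot\nabla u+\epsilon^{-2}\big(f(u)+b(\tau,x)\big),\qquad u(0,\cdot)=u_0^\epsilon .
\end{equation}
The coefficients depend on $\epsilon$ and are smooth on $[0,t_*]\times\T^N$. We assume that $b$ is given for all $\tau\in\R$, is smooth as a map from $\T^N$ to $C_b(\R)$, and satisfies $\sup_\tau\|b(\tau,\cdot)\|_{C^2}\to0$. We also assume that the flows of $-Y$ converge in $C([0,t_*];C^3)$. Comparison with solutions of $y'=f(y)\pm\|b\|_\infty$ shows that $u^\epsilon$ is uniformly bounded, and that
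\begin{equation}\label{bulk}
|u^\epsilon|\le1+o(1)\quad\hbox{for }t\ge\alpha,\hbox{ for each }\alpha>0 .
\end{equation}

Let $U(\tau,z,x)$ and $c(\tau,x)$ be given by Lemma \ref{lem-wave} for the forcing $b(\cdot,x)$. Put $r=4\gamma^{-1}\epsilon|\log\epsilon|$ and $\chi(s)=r\chi_1(s/r)$. Here $\chi_1$ is smooth and nondecreasing, equals $s$ on $[1/2,3/2]$, and is constant on $(-\infty,1/4]$ and on $[2,\infty)$. Given positive numbers $\nu=\nu(\epsilon)\to0$ and $\tau_1$, define for $\tau\ge\tau_1$
\begin{equation}\label{shifts}
q(\tau)=q_0e^{-\gamma(\tau-\tau_1)}+\frac{\epsilon\nu}\gamma,\qquad\eta(\tau)=\frac{2M_0q_0}\gamma\big(1-e^{-\gamma(\tau-\tau_1)}\big),\qquad\mu=\frac{2M_0\nu}\gamma,
\end{equation}
$$G(t,x,s)=U\Big(\tau,\frac{\chi(s)-r}\epsilon+\eta(\tau),x\Big)+q(\tau).$$
These are the shifts of \cite{ding}, except that the part of $\eta$ which grows linearly in time is replaced by the extra interface velocity $\mu$. The device of placing the layer to one side of the interface comes from \cite{ess}. The function $G$ is nondecreasing in $s$. By Lemma \ref{lem-wave} (i), at the argument appearing in $G$,
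\begin{equation}\label{tails}
U_z+|U_{zz}|\le C\epsilon^2\quad\hbox{if }|s-r|\ge r/2 .
\end{equation}

Let $H$ be admissible, and let $S(t,x,y)$ be a $\theta_0$-distance at scale $r$ which is $C^1$ in $t$. Outside its annulus set $S=|x-y|$. Then $G(t,x,S(t,x,y))$ is $C^1$ in $t$ and $C^2$ in $(x,y)\in\R^{2N}$. With $G$ evaluated at $s=S$, define
\begin{align*}
\mathcal R={}&G_t-\Delta_xG-Y\cdot\nabla_xG-\epsilon^{-2}(f(G)+b)-2p\cdot\nabla_xG_s-|p|^2G_{ss}\\
&+G_s\big(S_t-Y(t,x)\cdot p+H(t,y,p')-D^2_xS[\hat p]-r\big).
\end{align*}
Here $\nabla_x$ and $\Delta_x$ act on $G$ at fixed $s$, and the terms containing $s$-derivatives are zero outside the annulus.

\begin{lem}\label{lem-comp}
Let $v$ solve \eqref{ls}, let $E=\{v\le-\alpha\}$, and put $t_1=\epsilon^2\tau_1$. Suppose that $\mathcal R\ge0$ for $t\ge t_1$. If the inequality
$$u(t,x)\le G(t,x,S(t,x,y))\quad\hbox{for all }x\in\R^N\hbox{ and all }y\hbox{ with }(t,y)\in E$$
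holds at $t=t_1$, then it holds for $t_1\le t<t_*$.
\end{lem}

\begin{proof}
Let $\Phi=u(t,x)-G(t,x,S)$, and let $C_1$ be a Lipschitz constant of $\epsilon^{-2}f$ on an interval containing the ranges of $u$ and $G$. Suppose that the conclusion fails. By periodicity, for small $\iota>0$ the function $e^{-C_1t}\Phi-\iota/(t_*-t)$ attains a positive maximum over $x\in\R^N$, $(t,y)\in E$, at a point $(t_0,x_0,y_0)$ with $t_1<t_0<t_*$. At this point
\begin{equation}\label{maxx}
\nabla u=\nabla_xG+G_sp,\qquad D_x^2\Phi\le0 .
\end{equation}

Assume first that $G_s>0$ there. Take $J$ from Lemma \ref{lem-dist} and an orthonormal basis $e_j$ of $(p')^\perp$. Up to a constant, the function
$$(t,y)\mapsto e^{-C_1t}\Phi\big(t,x_0+J(y-y_0),y\big)-\frac\iota{t_*-t}$$
touches the indicator of $\{v>-\alpha\}$ from below at $(t_0,y_0)$. Its gradient there is $e^{-C_1t_0}G_sp'$. By Lemmas \ref{lem-known} and \ref{lem-dist},
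\begin{align*}
\Phi_t-C_1\Phi&>\sum_jD^2\Phi[(Je_j,e_j)]+G_sH(t_0,y_0,p')\\
&\ge\sum_j(D^2u-D_x^2G)[Je_j]+G_s\big(H(t_0,y_0,p')-r\big).
\end{align*}
In the direction $\hat p$, \eqref{maxx} gives
$$(D^2u-D_x^2G)[\hat p]\le2p\cdot\nabla_xG_s+|p|^2G_{ss}+G_sD_x^2S[\hat p].$$
The vectors $Je_j$ and $\hat p$ form an orthonormal basis of $\R^N$. Combining the last two inequalities with \eqref{gen} and \eqref{maxx}, we find
\begin{equation}\label{contra}
\epsilon^{-2}\big(f(u)-f(G)\big)-C_1\Phi>\mathcal R\ge0 .
\end{equation}
This contradicts the choice of $C_1$.

If $G_s=0$, then also $G_{ss}=0$ and $\nabla_xG_s=0$, because $G_s\ge0$ everywhere. Take $J=I$. The test function has zero gradient, and its Hessian is a positive multiple of $D^2u-D_x^2G\le0$. The super-solution inequality gives $\Phi_t-C_1\Phi>\Delta u-\Delta_xG$, and \eqref{contra} follows again.
\end{proof}

\begin{pro}\label{pro-crit}
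Let $H^\epsilon$ be admissible Hamiltonians for which the solutions $v^\epsilon$ of \eqref{ls} converge uniformly to a function $v$. Suppose that, for every $\tau_1>0$ and all small $\epsilon$, one can choose $S$ so that, with $H=H^\epsilon$,
\begin{equation}\label{crit}
\epsilon^2\mathcal R\ge\tfrac12(\eta'+\epsilon\mu)U_z+q'+f(U)-f(U+q)-\epsilon\nu .
\end{equation}
Then $u^\epsilon\to-1$ uniformly on $\{t\ge\alpha,\ v\le-\alpha\}$, for every $\alpha>0$.
\end{pro}

\begin{proof}
By \eqref{shifts}, $\frac12(\eta'+\epsilon\mu)=M_0q$ and $q'+\gamma q=\epsilon\nu$. So \eqref{crit} and Lemma \ref{lem-wave} (ii) give $\mathcal R\ge0$.

By (A3) there is a continuous function $\bar u_0$, independent of $\epsilon$, such that $u_0^\epsilon\le\bar u_0$ for small $\epsilon$ and $\bar u_0<a$ on $\{v_0\le-\alpha/4\}$. Let $\bar u$ solve \eqref{gen} with datum $\bar u_0$. Compose it with the flow of $-Y$, and rescale space by $\epsilon$ around any convergent sequence of points, and time by $\epsilon^2$. By parabolic estimates, every limit is a bounded solution of $u_\tau=\Delta u+f(u)$ with constant datum. Hence, for fixed $\tau$, $\bar u(\epsilon^2\tau,x)$ converges uniformly in $x$ to the solution of $y'=f(y)$, $y(0)=\bar u_0(x)$. We can therefore fix $\tau_1$ such that, for small $\epsilon$,
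$$u^\epsilon(t_1,\cdot)\le1+q_0/2\ \hbox{ on }\T^N,\qquad u^\epsilon(t_1,\cdot)\le-1+q_0/2\ \hbox{ on }\{v_0\le-\alpha/4\}.$$

Let $E=\{v^\epsilon\le-\alpha/2\}$ and $(t_1,y)\in E$. If $|x-y|\le3r$, then $v_0(x)\le-\alpha/4$ for small $\epsilon$, while $G\ge-1+q_0-o(1)$. If $|x-y|>3r$, then $G\ge1+q_0-o(1)$. Thus Lemma \ref{lem-comp} applies. Taking $x=y$ gives $u^\epsilon\le-1+o(1)$ on $E\cap\{\alpha\le t<t_*\}$. For small $\epsilon$, the set $E$ contains a neighborhood of $\{v\le-\alpha\}$. The proposition follows from continuity and \eqref{bulk}.
\end{proof}

\subsection{The limit of the wave speeds}

We now work under the assumptions of Theorem \ref{th-add}. In both cases $T:=\delta/\epsilon^2$ satisfies $T/|\log\epsilon|\to\infty$. By Brownian scaling, the law of
$$\Gamma(t)=\sup_{t-\delta\le t'\le t}\Big(\delta^{1/2}\|\xi^\delta(t')\|_{C^{4k}}+\delta^{3/2}\|\partial_t\xi^\delta(t')\|_{C^0}\Big)$$
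does not depend on $t$ or $\delta$, and it has Gaussian tails. A union bound over $O(1/\delta)$ intervals shows that, on an event $\Omega_\epsilon$ of probability tending to one,
\begin{equation}\label{beta}
\sup_{-1\le t\le t_*}\|\epsilon\xi^\delta(t)\|_{C^{4k}}+T^{-1/2}\sup_{0\le t\le t_*}\Gamma(t)\le\beta_\epsilon:=C\big(|\log\epsilon|/T\big)^{1/2}\to0 .
\end{equation}
Put $b(\tau,x)=\epsilon\xi^\delta(\epsilon^2\tau,x)$ for $-1\le\epsilon^2\tau\le t_*$, and extend it continuously by functions constant in $\tau$. Then \eqref{ac} is \eqref{gen} with $Y=0$. Given deterministic numbers $\mu=\mu(\epsilon)\to0$, define on $\Omega_\epsilon$
\begin{equation}\label{Heps}
H^\epsilon(t,x,p)=\big(\epsilon^{-1}c(t/\epsilon^2,x+r\hat p)+\mu\big)|p| ,
\end{equation}
and set $H^\epsilon=0$ elsewhere.

\begin{lem}\label{lem-speed}
The Hamiltonians \eqref{Heps} satisfy the assumptions of Lemma {\rm\ref{lem-wz}}, with $H_0=d(x)|p|$ and $H_i=c_0\sigma_i(x)|p|$.
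\end{lem}

\begin{proof}
We first shorten the memory of $c$. Let $b^t(\tau,x)=\epsilon\xi^\delta(t',x)$, where $t'$ is the point of $[t-\delta,t]$ nearest to $\epsilon^2\tau$. Define
$$F(t,x)=\epsilon^{-1}c[b^t(\cdot,x)](t/\epsilon^2)\quad\hbox{if }\Gamma(t)<\beta_0T^{1/2},\qquad F(t,x)=0\quad\hbox{otherwise}.$$
This field is stationary in $t$ and is determined by the Brownian increments on $[t-2\delta,t]$. On $\Omega_\epsilon$, the difference $\epsilon^{-1}c(t/\epsilon^2,\cdot)-F(t,\cdot)$ is at most $C\epsilon^{-1}e^{-\gamma T}$ in $C^0$ by Lemma \ref{lem-wave} (iii), and at most $C\epsilon^{-1}$ in $C^{4k}$. By interpolation it tends to zero in $C^k$, uniformly in $t$.

Next we compare with the frozen speed. Suppose that $\Gamma=\Gamma(t)<\beta_0T^{1/2}$. Since $|\partial_\tau b^t|\le\Gamma T^{-3/2}$, Lemma \ref{lem-wave} (iii) and (iv) give
$$\|\epsilon F(t)-\bar c(\epsilon\xi^\delta(t))\|_{C^0}\le C\Gamma T^{-3/2}.$$
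Each of the two terms is at most $C\Gamma T^{-1/2}$ in $C^{4k}$, so their difference is at most $C\Gamma T^{-5/4}$ in $C^k$. Expanding $\bar c$, we obtain
\begin{equation}\label{expand}
\big\|F(t)-c_0\xi^\delta(t)-\tfrac\epsilon2\bar c''(0)\xi^\delta(t)^2\big\|_{C^k}\le C\epsilon^{-1}T^{-5/4}(1+\Gamma^3).
\end{equation}
This also holds when $\Gamma\ge\beta_0T^{1/2}$, since the left side is then at most $C\epsilon^{-1}\Gamma^3T^{-3/2}$.

For $(x,e)\in\Sigma$ set
$$R^\epsilon(t,x,e)=F(t,x+re)-\E F(t,x+re)-c_0\xi^\delta(t,x).$$
Since $\epsilon^{-1}T^{-1/2}=\delta^{-1/2}$, \eqref{expand} bounds each $L^m$ norm of $\|R^\epsilon(t)\|_{C^k}$ by $C\delta^{-1/2}(T^{-1/2}+r)$, as required.

It remains to show that $\E F\to d$ in $C^k$. In case (a), changing the signs of all the $B_i$ leaves $\Gamma$ unchanged and changes the sign of $F$, by Lemma \ref{lem-wave} (iv). So $\E F=0$. In case (b), $\epsilon^{-1}T^{-1}=\epsilon/\delta$ is bounded, so the expectation of the right side of \eqref{expand} is $O(T^{-1/4})$. Since $\E(\xi^\delta)^2=\delta^{-1}\|\rho\|_{L^2}^2\sum_i\sigma_i^2$, the claim follows.
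\end{proof}

\subsection{Proofs of Theorem \ref{th-add} and Proposition \ref{pro-sharp}}

\begin{proof}[Proof of Theorem $\ref{th-add}$]
We verify \eqref{crit} on $\Omega_\epsilon$, with $S=|x-y|$ and $H^\epsilon$ from \eqref{Heps}. Write $x=y+se$ with $|e|=1$. Then $p=p'=e$, $S_t=0$ and $D_x^2S[e]=0$. By \eqref{wave},
\begin{align*}
\epsilon^2\mathcal R={}&\eta'U_z+q'+f(U)-f(U+q)-\epsilon^2\Delta_xU-2\epsilon\chi'\,e\cdot\nabla_xU_z\\
&+(1-\chi'^2)U_{zz}-\epsilon\chi''U_z+U_z\Big(\chi'\big(c(\tau,y+re)+\epsilon\mu-\epsilon r\big)-c(\tau,x)\Big).
\end{align*}
By Lemma \ref{lem-wave} and \eqref{beta}, $|\Delta_xU|+|\nabla_xU_z|+|\nabla_xc|\le C\beta_\epsilon$. If $|s-r|\ge r/2$, the second line and $\epsilon\mu U_z$ are $O(\epsilon^2)$ by \eqref{tails}. If $|s-r|\le r/2$, then $\chi(s)=s$ and $y+re=x-\epsilon(z-\eta)e$, where $z$ is the second argument of $U$. Hence
$$U_z\,|c(\tau,y+re)-c(\tau,x)|\le C\epsilon\beta_\epsilon(1+|z|)e^{-\gamma|z|}\le C\epsilon\beta_\epsilon .$$
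Thus \eqref{crit} holds with $\nu=C(\beta_\epsilon+r)$, where $C$ does not depend on $\tau_1$ or on $\mu\in[0,1]$. Let $\mu$ be given by \eqref{shifts} for this $\nu$.

By Lemmas \ref{lem-speed} and \ref{lem-wz} and Theorem \ref{th-flow} (ii), $v^\epsilon\to v$ uniformly in probability. Every sequence $\epsilon\to0$ has a subsequence along which, almost surely, this convergence holds and $\Omega_\epsilon$ eventually occurs. Proposition \ref{pro-crit} then gives \eqref{phases} on $\{v\le-\alpha\}$. The statement on $\{v\ge\alpha\}$ follows by applying this to $-u^\epsilon$, which replaces $f$, $B_i$, $d$, $v$ by $-f(-\cdot)$, $-B_i$, $-d$, $-v$.
\end{proof}

\begin{proof}[Proof of Proposition $\ref{pro-sharp}$]
Since $f$ is cubic, there is $b_*>0$ such that every solution of $y'=f(y)+b_*$ on $[0,1]$ satisfies $y(1)\ge2$. Put $T=\delta/\epsilon^2\ge1$. The events
$$\big\{\epsilon\xi^\delta(t,x_0)\ge b_*+1\ \hbox{ for }2j\delta\le t\le(2j+1)\delta\big\},\qquad j\in\mathbb N,$$
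are independent. Each requires a fixed stationary Gaussian process to exceed $(b_*+1)T^{1/2}$ on a unit interval. By the Cameron--Martin formula, its probability is at least $e^{-CT}$, and this is at least $\epsilon$ if $c_1$ is small. The interval $I$ contains at least $1/(C\delta)\gg1/\epsilon$ of these time windows. So one of the corresponding events occurs, with probability tending to one.

As in \eqref{beta}, we may also assume that $\|\epsilon\xi^\delta(t)\|_{C^1}\le|\log\epsilon|$ for all $t\le t_*$. Then $|u^\epsilon|\le|\log\epsilon|$, and $\epsilon\xi^\delta\ge b_*$ for $|x-x_0|\le\epsilon^{1/2}$ during the selected window. Use the variables $\tau=(t-2j\delta)/\epsilon^2\in[0,1]$ and $x'=(x-x_0)/\epsilon$, and take $y(0)=-|\log\epsilon|$. Since $f'\le1$, the function $y(\tau)-\epsilon e^{2\tau}\sum_i\cosh x_i'$ is a sub-solution in this cylinder. It lies below $u^\epsilon$ on the parabolic boundary. Hence $u^\epsilon\ge2-O(\epsilon)$ at $\tau=1$, $x=x_0$. By symmetry, $u^\epsilon(\cdot,x_0)$ also goes below $-1$ in $I$.
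\end{proof}

\section{Convergence for transport noise}

For fixed $\epsilon$, replace $B_i$ by $B_i^\delta$ in \eqref{rw}. By Lemma \ref{lem-wz}, the coefficients of the transformed parabolic equation converge as $\delta\to0$, so the solutions converge uniformly in probability. Choosing $\delta(\epsilon)$ small enough, we see that it suffices to prove Theorem \ref{th-transport} for \eqref{gen} with
$$b=0,\qquad Y=\sum_iY_i\dot B_i^{\delta(\epsilon)},$$
where $\delta(\epsilon)\to0$ is arbitrary. We will use no bound on $Y$ itself.

Let $X_t$ be the flow of $-Y$, with $X_t=\mathrm{id}$ for $t\le0$, and put $X_{t,t'}=X_{t'}\circ X_t^{-1}$. Set $\nu=\epsilon^{1/40}$ and $H^\epsilon=Y\cdot p+\mu|p|$, with $\mu$ as in \eqref{shifts}. By Lemma \ref{lem-wz} and Theorem \ref{th-flow}, we may pass to a subsequence and fix a realization for which $v^\epsilon\to v$ uniformly, the flows converge, and
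\begin{equation}\label{holder}
\|X_{t,t'}-\mathrm{id}\|_{C^7}\le C\min\{1,|t-t'|^{2/5}\}\quad\hbox{for }t,t'\le t_*,
\end{equation}
with $C$ independent of $\epsilon$. Now $U=\phi$, and it remains to construct $S$.

\subsection{A corrected distance}

The operator $\mathcal D=\partial_t-Y(t,x)\cdot\nabla_x-Y(t,y)\cdot\nabla_y$ annihilates $X_{t,t'}(x)$ and $X_{t,t'}(y)$. Moreover,
\begin{equation}\label{material}
S_t-Y(t,x)\cdot p+H^\epsilon(t,y,p')=\mathcal DS+\mu|p'| .
\end{equation}
We first average the Euclidean distance along trajectories:
$$S^0(t,x,y)=\int\rho_{\epsilon^{3/2}}(t-t')\,|X_{t,t'}(x)-X_{t,t'}(y)|\,dt' .$$
Since $\int\rho'=0$, \eqref{holder} gives
\begin{equation}\label{DS0}
|\mathcal DS^0|\le Cr\epsilon^{-9/10}\quad\hbox{for }|x-y|\le3r .
\end{equation}

We use the polar variables $(y,s,e)$, where $x=y+se$, $0\le s\le1$ and $|e|=1$. We have $X_{t,t'}(x)-X_{t,t'}(y)=sAe$ with $A=\int_0^1DX_{t,t'}(y+\lambda se)\,d\lambda$. Hence $S^0=s(1+n)$, where $n$ has $C^3$ norm $O(\epsilon^{3/5})$ in the polar variables. Since $\nabla_xS^0=(1+n+sn_s)e+\nabla_en$, the defect
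$$g=|\nabla_xS^0|^2-1$$
has $C^2$ norm $O(\epsilon^{3/5})$ in these variables. The same is true of $g(t',X_{t,t'}x,X_{t,t'}y)$ for $s\le3r$ and all $t'\le t$. Indeed, the change of variables $(y,s,e)\mapsto(X_{t,t'}y,s|Ae|,Ae/|Ae|)$ is bounded in $C^2$.

The defect leaves a residual $g\phi''$, which need not be $o(\epsilon)$. However, $\phi''$ is orthogonal to $\phi'$, so a damped corrector can remove it. Put $j=\phi''/\phi'$. This function is bounded with all its derivatives, because $f'(\pm1)<0$ and $j'=-f'(\phi)-j^2$. The kernel $K(\tau,z)=(e^{\tau L}\phi'')(z)/\phi'(z)$ solves
$$K_\tau=K_{zz}+2jK_z,\qquad K(0,\cdot)=j,$$
so $K$, $K_z$ and $K_{zz}$ are bounded. By \eqref{gap} they are also $O(e^{C|z|-2\gamma\tau})$. Their integrals in $\tau$ therefore converge absolutely and are $O(1+|z|)$. Define
$$\omega(t,z,x,y)=\epsilon^{-2}\int_{-\infty}^tK\Big(\frac{t-t'}{\epsilon^2},z\Big)\,g(t',X_{t,t'}x,X_{t,t'}y)\,dt' .$$
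With $z$ held fixed, this function satisfies
\begin{equation}\label{omega}
\epsilon^2\mathcal D\omega=\omega_{zz}+j(z)(2\omega_z+g).
\end{equation}
Its derivatives of order at most two in $(z,y,s,e)$ are $O(\epsilon^{3/5}(1+|z|))$. For $r/8\le s\le3r$ we finally set
$$z=\frac{S^0-r}\epsilon+\eta(\tau),\qquad S=S^0+\epsilon\,\omega(t,z,x,y),\qquad Z=\frac{S-r}\epsilon+\eta(\tau)=z+\omega .$$

\begin{lem}\label{lem-corr}
Let $\theta=\epsilon^{11/20}$. For small $\epsilon$, the function $S$ is a $\theta$-distance at scale $r$, we have $|\omega_z|\le\theta$, and
\begin{equation}\label{identity}
\epsilon\big(\mathcal DS-D_x^2S[\hat p]\big)=j(Z)\big(|p|^2-1\big)+\eta'\omega_z+O(\epsilon^{21/20}).
\end{equation}
\end{lem}

\begin{proof}
In the variables $y$ and $w=(x-y)/r$, the function $z$ and its first two derivatives are $O(|\log\epsilon|)$. Since $\theta$ dominates $\epsilon^{3/5}$ times any power of $|\log\epsilon|$, the first two assertions follow. They imply that $\hat p=e+O(\theta)$ and $rD_x^2S=(I-e\otimes e)/|w|+O(\theta)$. Therefore
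$$|p|^2=(\partial_sS)^2+O(\theta^2),\qquad\epsilon D_x^2S[\hat p]=\epsilon\,\partial_s^2S+O(\theta^2).$$
Now $\partial_sS=(1+\omega_z)\partial_sS^0+\epsilon\omega_s$, while $(\partial_sS^0)^2=1+g+O(\theta^2)$ and $\partial_s^2S^0=O(\theta)$. Since $\epsilon\le\theta$, we obtain
\begin{equation}\label{two}
|p|^2=1+g+2\omega_z+O(\theta^2),\qquad\epsilon D_x^2S[\hat p]=\omega_{zz}+O(\theta^2).
\end{equation}
By the chain rule,
$$\epsilon\mathcal DS=\epsilon(1+\omega_z)\mathcal DS^0+\eta'\omega_z+\epsilon^2\mathcal D\omega .$$
The first term is $O(\epsilon^{11/10}|\log\epsilon|)$ by \eqref{DS0}. Insert \eqref{omega} and \eqref{two}, and use $j(z)=j(Z)+O(\theta)$ and $\theta^2=\epsilon^{11/10}$. This gives \eqref{identity}.
\end{proof}

\subsection{Proof of Theorem \ref{th-transport}}

We evaluate $\mathcal R$ for the function $S$ just constructed. Where $|S-r|\le r/2$ we have $G=\phi(Z)+q$. By \eqref{material}, \eqref{identity} and the identity $j\phi'=\phi''=-f(\phi)$,
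\begin{align*}
\epsilon^2\mathcal R&=\eta'\phi'+q'-f(\phi+q)-|p|^2\phi''+\epsilon\phi'\big(\mathcal DS+\mu|p'|-D_x^2S[\hat p]-r\big)\\
&=\big(\eta'(1+\omega_z)+\epsilon\mu|p'|\big)\phi'+q'+f(\phi)-f(\phi+q)+O(\epsilon^{21/20}).
\end{align*}
Where $|S-r|\ge r/2$, every term containing $\phi'$ or $\phi''$ is $O(\epsilon^2)$, by \eqref{tails} and \eqref{identity}, and so is $f(\phi)$. Since $1+\omega_z\ge1/2$, $|p'|\ge1/2$ and $\epsilon^{21/20}=o(\epsilon\nu)$, inequality \eqref{crit} holds everywhere for small $\epsilon$.

Proposition \ref{pro-crit} now gives the convergence on $\{v\le-\alpha\}$. Applying the result to $-u^\epsilon$ gives it on $\{v\ge\alpha\}$. As the subsequence was extracted from an arbitrary sequence $\epsilon\to0$, \eqref{phases} follows. \qed

\end{document}
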